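# The Markov Property and the Hamiltonian of $\Phi^4_3$ in Infinite Volume, via Rademacher and Sobolev-to-Lipschitz Properties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, throughout the high-temperature phase, the $\Phi^4_d$ measures on $\mathbb R^d$, $d=2,3$, have the global Markov property, and that their Hamiltonian is the Dirichlet operator of the time-zero measure. As an application, we obtain the integral Varadhan asymptotics for the Hamiltonian semigroup with respect to the $L^2$-distance.

## 1. Introduction and Main Results

### 1.1. Introduction

In Araki's canonical formalism [Ara], a scalar quantum field is described by the law $\nu$ of its time-zero field in the vacuum. The state space is $L^2(\nu)$, and the Hamiltonian $H$ is given by
$$\|H^{1/2}F\|^2=\frac12\int\|DF\|^2\,d\nu ,\tag{1.1}$$
where $D$ is the $L^2$-gradient. For a model constructed by Euclidean methods, this description raises two questions.

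- **(M)** Do the time-zero fields generate the whole physical Hilbert space? Equivalently, are past and future conditionally independent given the time-zero field, as in Nelson's reconstruction [Nel]?
- **(D)** Is $H$ the operator obtained by closing (1.1) from cylinder functions, so that $\nu$ determines the dynamics?

In *two* dimensions, Albeverio, Høegh-Krohn and Zegarliński [AHZ] answered (M) for weakly coupled polynomial interactions. Albeverio and Høegh-Krohn [AH] showed that $H$ agrees with the Dirichlet operator of $\nu$ on a dense domain. This does not identify the two self-adjoint operators, and we know of no later solution of (D) for $\Phi^4_2$ in infinite volume.

In *three* dimensions, the infinite-volume measure has been known since [FO, MS]; see also [BFS2, GH, DHYZ]. Barashkov and Gunaratnam [BG] recently proved a Markov property on cylinders, that is, in finite spatial volume. On $\mathbb R^3$ even the formulation of a Gibbs property is unclear, as pointed out in [DHYZ]. To our knowledge, both (M) and (D) were open there for every positive coupling.

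We answer both questions, for $d=2,3$, in the whole high-temperature phase.

The organizing idea comes from Dello Schiavo and Suzuki [DS]. They identify an analytically defined object by comparing it, from both sides, with the Lipschitz functions of an extended distance. The Rademacher property puts Lipschitz functions in the domain of a form, and the Sobolev-to-Lipschitz property goes the other way. We distribute these two roles between two *different* forms. The closure of (1.1) has the Rademacher property, while the semigroup of $H$ produces Lipschitz functions. The two forms must therefore coincide.

To produce Lipschitz functions we observe the time-zero field through white noise. This is Eldan's stochastic localization [Eld, CE]. Its combination with the Ding–Song–Sun inequality [DSS] and with skeleton inequalities is due to Bauerschmidt and Dagallier [BD], who used it in the bulk to prove a log-Sobolev inequality. The new steps are an estimate for the model pinned on a hyperplane (§3), and a proof that conditional expectations given the observation survive the continuum limit (§4).

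### 1.2. Main Results

Fix $d\in\{2,3\}$, $\lambda>0$ and $m\in\mathbb R$. Let $\varepsilon=\varepsilon_j\to0$ with $1/\varepsilon\in\mathbb N$, and let $L=L_j\to\infty$ be even integers. On $\Lambda=\varepsilon\mathbb Z^d/L\mathbb Z^d$ write $\int$ for Riemann sums, and let $G$ be the kernel of $(1-\Delta)^{-1}$. Define
$$\mu_j(d\phi)\propto\exp\Big(-\int_\Lambda \tfrac12|\nabla\phi|^2+\tfrac\lambda4\phi^4+\tfrac a2\phi^2\Big)d\phi,\qquad a=m-3\lambda G(0)+6\lambda^2\!\int G^3 .$$
Let $S(w)=\mathbb E_j[\phi(0)\phi(w)]$. We assume throughout that the susceptibility is bounded:
$$\bar\chi:=\sup_j\int_\Lambda S<\infty .\tag{1.2}$$
This condition defines the high-temperature phase. For each $\lambda$ it holds for all $m$ above a finite critical value [BD, §1].

We regard lattice fields as functions which are constant on the cubes centred at the sites, and vanish outside a centred fundamental box. By (1.2), $(\mu_j)$ is tight on $\mathcal S'(\mathbb R^d)$. Let $\mu$ be any limit point, and pass to a subsequence converging to it.

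Write $w=(t,x)$, $\mathfrak h=L^2(\mathbb R^{d-1})$ with norm $\|\cdot\|$, and $X=\mathcal S'(\mathbb R^{d-1})$. The sharp-time fields $\phi_t\in X$ exist under $\mu$ (§2.3). Let $\nu$ be the law of $\phi_0$. Let $\Sigma_0,\Sigma_+,\Sigma_-$ be the completed $\sigma$-algebras generated by $\phi_0$, by $(\phi_t)_{t>0}$ and by $(\phi_t)_{t<0}$.

*On the Markov property.* Our first result answers (M).

**Theorem 1.1.** *The $\sigma$-algebras $\Sigma_+$ and $\Sigma_-$ are conditionally independent given $\Sigma_0$. The map $F\mapsto\mathbb E[F|\Sigma_0]$ identifies the Osterwalder–Schrader Hilbert space with $L^2(\nu)$, and $e^{-tH}$ with the operator $T_tf=\mathbb E[f(\phi_t)|\phi_0]$.*

*On the Hamiltonian.* Let $\mathcal C_0$ consist of the functions $F=f(\phi(h_1),\dots,\phi(h_n))$ on $X$, with $f\in C_b^\infty$ and $h_i\in C_c^\infty(\mathbb R^{d-1})$. Set $DF=\sum_i\partial_if\,h_i$.

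**Theorem 1.2.** *The form $\mathcal E(F)=\frac12\int\|DF\|^2d\nu$ on $\mathcal C_0$ is closable. Its closure $(\mathcal E,\mathcal F)$ is the quadratic form of $H$. In particular, $\nu$ determines $H$ and $\mu$.*

*On the Varadhan asymptotics.* On $X$ consider the extended distance $\mathsf d(\phi,\psi)=\|\phi-\psi\|$, which is infinite if $\phi-\psi\notin\mathfrak h$. We call $f\in L^\infty(\nu)$ *$\ell$-Lipschitz* if some Borel version is $\ell$-Lipschitz for $\mathsf d$ on a set of full measure.

**Theorem 1.3.** *A function $f\in L^\infty(\nu)$ is $1$-Lipschitz if and only if $f\in\mathcal F$ and $\|Df\|\le1$ a.e. For Borel sets $A,B$ of positive measure,*
$$\lim_{t\downarrow0}-2t\log\langle 1_A,e^{-tH}1_B\rangle=\sup\mathsf d(A',B')^2,$$
*where the supremum is over Borel sets $A'\subset A$, $B'\subset B$ with $\nu(A\setminus A')=\nu(B\setminus B')=0$.*

**Remark 1.4 (Scope).** The form $\mathcal E$ lives on the time-zero field. It is not the form of stochastic quantization on $L^2(\mu)$, studied for instance in [ZZ, Nag]. We make no claim at or below the critical temperature. Theorem 1.2 asserts that $\mathcal C_0$ is a form core, not an operator core.

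*Notation.* Constants $C$ do not depend on $j$ or on the parameters $q,r,s,y$ below. We discard finitely many $j$ when convenient. We write $\Pi=\{t=0\}$ and $\delta_\tau=\varepsilon^{-1}1_{\{t=\tau\}}$. Lattice distances are taken on the torus.

## 2. Auxiliary results

### 2.1. Correlation inequalities

For $W\ge0$ and $y$ on $\Lambda$, let
$$\mu^{W,y}\propto\exp\Big(\int y\phi-\tfrac12W\phi^2\Big)\mu_j .$$
Let $S^W$ and $u_4^W$ be the two-point function and the fourth cumulant of $\mu^{W,0}$. We also regard $S^W$ as an operator on $L^2(\Lambda)$. We use the following known facts.

- **(C1)** *Griffiths and FKG* [GJ]. We have $0\le S^W\le S^{W'}$ if $W\ge W'$. Increasing functions are positively correlated under every $\mu^{W,y}$.
- **(C2)** *Ding–Song–Sun* [DSS], in the form of [BD, §2]. We have $0\le\operatorname{Cov}^{W,y}(\phi(w),\phi(w'))\le S^W(w,w')$. The same holds for $\phi^4$ ferromagnets on any finite graph.
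- **(C3)** *Lebowitz and first skeleton inequality* [BFS1]. We have $-6\lambda\int\prod_{i=1}^4S^W(w_i,w)\,dw\le u^W_4(w_1,\dots,w_4)\le0$.
- **(C4)** *Monotonicity* [MMS, Heg]. The function $S(t,x)$ is non-increasing in $t\in[0,L/2]$.
- **(C5)** *Gaussian domination* [FSS]. For every lattice vector field $g$, $\mathbb E_j\exp(\int g\cdot\nabla\phi)\le\exp(\frac12\int|g|^2)$.

Let $\partial F$ denote the gradient in $L^2(\Lambda)$.

**Lemma 2.1.** *Let $k,k'\ge0$ be functions on $\Lambda$.*

*(a) If $|\partial F|\le k$ and $|\partial F'|\le k'$ pointwise, then $|\operatorname{Cov}^{W,y}(F,F')|\le\langle k,S^Wk'\rangle$.*

*(b) If $0\le\partial F\le k$ and $g(w)=\operatorname{Cov}^{W,y}(F,\phi(w))$, then for every $U\ge0$,*
$$0\le g\le S^{W+U}k+S^{W+U}(Ug).\tag{2.1}$$

*Proof.* (a) The functions $\langle k,\phi\rangle\pm F$ and $\langle k',\phi\rangle\pm F'$ are increasing. As in [New], FKG gives $|\operatorname{Cov}(F,F')|\le\operatorname{Cov}(\langle k,\phi\rangle,\langle k',\phi\rangle)$. Now apply (C2).

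(b) Let $\phi\sim\mu^{W,y}$ and $Z=U\phi+\sqrt U\xi$, with $\xi$ an independent lattice white noise. Given $Z$, the law of $\phi$ is $\mu^{W+U,y+Z}$. Put $\psi(\phi)=\mathbb E\big[\mathbb E[\phi(w)|Z]\,\big|\,\phi\big]$. Then
$$g(w)=\mathbb E\operatorname{Cov}(F,\phi(w)|Z)+\operatorname{Cov}(F,\psi).$$
By (a), the first term is at most $(S^{W+U}k)(w)$. By (C2), $\partial\psi\le S^{W+U}(w,\cdot)U$. Thus $S^{W+U}(U\phi)(w)-\psi(\phi)$ is increasing, and FKG bounds the second term by $S^{W+U}(Ug)(w)$. ∎

As $q\to\infty$, the measure $\mu^{W+q1_A,0}$ converges, with its moments, to the measure conditioned on $\phi=0$ on $A$. In particular,
$$S^{W+q1_A}(w,w')\to0\quad\text{if $A$ separates $w$ from $w'$.}\tag{2.2}$$

### 2.2. The two-point function

We use the standard bounds $\|G\|_1=1$, $\|G\|_2\le C$, and
$$G(w)\le C\Big(1+\frac1{|w|+\varepsilon}\Big)\ \ (d=3),\qquad G(w)\le C\log\Big(2+\frac1{|w|+\varepsilon}\Big)\ \ (d=2).$$

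We also use the large-mass estimate of Brydges, Fröhlich and Sokal [BFS2], in the version uniform over tori proved in [BD, §4]: *for some constant $M>0$, the difference between $S^M$ and the kernel of $(1+M-\Delta)^{-1}$ is bounded uniformly in $\varepsilon$, $L$ and $w$.* By the resolvent identity and $\|G\|_2\le C$, this gives $\|S^M-G\|_\infty\le C$.

Define
$$\sigma(t)=\int S(t,x)\,dx,\qquad Ju=6\lambda^2\Big(u\int S^3-S^3*u\Big).$$

**Lemma 2.2.** *The following hold.*

1. *$\|S-G\|_\infty\le C$.*
2. *$b:=a+3\lambda S(0)-6\lambda^2\int S^3\ge-C$. If $d=2$, then also $a+3\lambda S(0)\le C$.*
3. *$\sigma(t)\le\sigma(0)\le\bar\sigma:=\bar\chi+1$, and $\sigma(t)\le\bar\chi/|t|$.*
4. *$\int S(t,x)^2dx\le C\log(2+1/(|t|+\varepsilon))$.*
5. *$0\le J\le C(1-\Delta)$ as Fourier multipliers.*

*Proof.* From $S^M\le G+C$ and (1.2) we get $\|S^M\|_2^2\le\|S^M\|_2\|G\|_2+C$, hence $\|S^M\|_2\le C$. Apply (2.1) twice with $F=\phi(0)$ and $U=M$:
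$$S^M\le S\le S^M+M\,S^M*S^M+M^2\,S^M*S^M*S\le S^M+C .$$
This proves 1, and then $\|S\|_2\le C$ in the same way. Item 2 follows from $|S^3-G^3|\le C(S^2+G^2)$, and from $\int G^3\le C$ when $d=2$.

By (C5), $\sigma(0)-\sigma(t)\le|t|/2$. Averaging over $t\in(0,1]$ and using (C4) gives 3. For 4, use 1 on $\{|x|\le1\}$, and $S^2\le CS$ elsewhere.

The symbol of $J$ is $6\lambda^2\int S^3(1-\cos p\cdot w)\,dw$. By 1, $S^2(1-\cos p\cdot w)\le C(1+|p|^2)$. This gives 5. ∎

### 2.3. Sharp-time fields

On the lattice, let $\phi_t$ be the slice nearest to $t$. It belongs to the finite-dimensional space $\mathfrak h_j\subset\mathfrak h$ of lattice functions. Let $\pi_j$ be the orthogonal projection onto $\mathfrak h_j$. By Lemma 2.2 and (C5),
$$\mathbb E_j\phi_t(h)^2\le\bar\sigma\|h\|^2,\qquad \mathbb E_j\big(\phi_t(h)-\phi_{t'}(h)\big)^2\le(|t-t'|+\varepsilon)\|h\|^2 .$$
Hence, under $\mu$, $\phi_t(h)$ exists as the $L^2$-limit of fields smeared in time. The process $(\phi_t)$ is stationary, invariant under time reflection, and $L^2$-continuous on test functions. Its finite-dimensional distributions are the limits of the lattice ones.

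Let $\mathcal C$ consist of the functions $F=f(\phi_{t_1}(h_1),\dots,\phi_{t_n}(h_n))$, with $f\in C_b^\infty$ and $h_i\in C_c^\infty$. On the lattice, with the times rounded,
$$|\partial F|\le k_F:=\sum_i\|\partial_if\|_\infty\,|\pi_jh_i|\,\delta_{t_i}.$$

Fix an orthonormal basis $(e_n)\subset C_c^\infty$ of $\mathfrak h$ whose span is dense in $\mathcal S$. Let $P_n$ be the projection onto the span of $e_1,\dots,e_n$. Then $\mathsf d(\phi,\psi)=\sup_n\|P_n(\phi-\psi)\|$.

## 3. Pinning on a hyperplane

For $r\ge0$ and $w=(t,x)$, set
$$S_r=S^{r\delta_0},\qquad v_r(t)=\int_\Pi S_r(w,z)\,dz,\qquad \omega_r(t)=S(0)-S_r(w,w)\ge0 .$$
The function $\omega_r$ measures how much the pinning spoils the mass renormalization.

### 3.1. The pinned susceptibility

**Lemma 3.1.** *For $r\ge2$,*
$$\omega_r(t)\le C(1+1/|t|),\qquad\int_{|t|\le1}\omega_r\le C\log r .$$

*Proof.* Let $0<t\le L/2$ and $\tau=t\wedge1$. Condition on the field on the two hyperplanes at times $t-\tau$ and $t-\tau+L/2$. The two remaining slabs are then independent, with mirror-image laws. Hence
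$$S(0)-S(2\tau,0)=\mathbb E_j\operatorname{Var}\big(\phi(w)\,\big|\,\text{hyperplanes}\big).$$
By (C2), the conditional variance is at most its value for zero boundary data. The open slab containing $w$ does not meet $\Pi$, so by (C1) this value is at most $S_r(w,w)$. Thus $\omega_r(t)\le S(2\tau,0)\le C/\tau$.

Next, (2.1) with $F=\phi(w)$ and $U=r\delta_0$ gives
$$\omega_r(t)\le r\int S(t,x)^2dx\le Cr\log\big(2+1/(|t|+\varepsilon)\big).$$
If $\varepsilon\le r^{-2}$, this shows $\int_{|t|\le r^{-2}}\omega_r\le C$. Otherwise that integral equals $\varepsilon\omega_r(0)\le\varepsilon S(0)\le C$. The range $r^{-2}<|t|\le1$ contributes at most $C\log r$ by the first bound. ∎

**Proposition 3.2.** *There is $r_0$ such that the following holds for $r\ge r_0$. If $k\ge0$ and $u=S_rk$, then*
$$\|u\|_{H^1}^2:=\|u\|_2^2+\|\nabla u\|_2^2\le C\langle u,k\rangle .\tag{3.1}$$
*Moreover,*
$$\|v_r\|_\infty+\|v_r\|_{L^2(dt)}\le\frac Cr,\qquad v_r(0)\le\frac1r+\frac{C\log r}{r^2}.\tag{3.2}$$

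*Proof. Step 1.* Integration by parts gives
$$\big(-\Delta_w+r\delta_0+a+3\lambda S_r(w,w)\big)S_r(w,w')+\lambda\,u_4^{r\delta_0}(w,w,w,w')=\varepsilon^{-d}1_{w=w'}.\tag{3.3}$$
By (C3), the bound $S_r\le S$, and $b\ge-C$, the function $u\ge0$ satisfies
$$(-\Delta+J+r\delta_0)\,u\le k+(C+3\lambda\omega_r)\,u .\tag{3.4}$$

*Step 2.* A function $f$ of $t$ satisfies $f(t)^2\le2f(0)^2+2|t|\,\|f'\|_2^2$. By Lemma 3.1, for $0<\tau\le1$,
$$\int\omega_rf^2\le C\log r\,f(0)^2+C\tau\|f'\|_2^2+C\tau^{-1}\|f\|_2^2 .$$
Fix $\tau$ small and then $r_0$ large. Multiply (3.4) by $u$, integrate, and apply the last inequality for each $x$. Since $J\ge0$, we obtain
$$\|\nabla u\|_2^2\le2\langle u,k\rangle+C\|u\|_2^2 .$$
The operator $S_r$ is positive semidefinite with norm at most $\bar\chi$, so $\|u\|_2^2\le\bar\chi\langle u,k\rangle$. This proves (3.1).

*Step 3.* Now let $k$, and hence $u$, depend on $t$ only, and take all norms in $t$. Fix a smooth $0\le\zeta\le1$ supported in $[-1,1]$ with $\zeta(0)=1$. By Lemma 2.2, $\|(-\Delta+J)\zeta\|_2\le C$. Testing (3.4) against $\zeta$ gives
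$$r\,u(0)\le\int\zeta k+C\|u\|_2+3\lambda\int_{|t|\le1}\omega_ru .\tag{3.5}$$

Suppose that either $k=\delta_\tau$ for some $\tau$, or $\|k\|_2=1$. In both cases $\int\zeta k\le C$ and $\langle u,k\rangle\le C\|u\|_{H^1}$. So (3.1) gives $\|u\|_{H^1}\le C$, whence $u(t)\le u(0)+C|t|^{1/2}$. By Lemma 3.1, (3.5) becomes
$$r\,u(0)\le C+C\log r\,u(0).$$
After enlarging $r_0$, we get $u(0)\le C/r$. Since $u(0)=\int v_rk$, this is the first part of (3.2).

Finally take $k=\delta_0$, so that $u=v_r$. Inserting the first part of (3.2) into (3.5) gives $r\,v_r(0)\le1+C\log r/r$. ∎

By Young's inequality in $x$, for $F\in\mathcal C$, $r\ge r_0$ and $1\le p\le\infty$,
$$\|S_rk_F\|_{L^p(\Pi)}\le C_F/r,\qquad\|Sk_F\|_{L^p(\Pi)}\le C_F .\tag{3.6}$$

### 3.2. Decay and compactness

The first part of the next proof is a version of the Simon–Lieb argument [Sim, Lie].

**Corollary 3.3.**

*(a) There is $c>0$ with $\sup_t\int_{|x|>R}S(t,x)\,dx\le Ce^{-cR}$.*

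*(b) For $s\ge r_0$ and lattice times $0<t,t'\le L/4$,*
$$\int S_s\big((t,x),(-t',x')\big)\,dx'\le C/s+C/L .$$

*Proof.* (a) Fix $j$. By the $L^2$-bound in (3.2), there is a constant $t_1$, independent of $j$, and a lattice time $\tau\in(0,t_1]$ such that $qv_q(\tau)\le\frac14$ along a sequence $q\to\infty$.

By cubic symmetry, (3.2) also applies to the hyperplanes $\{x_1=\pm\tau\}$. Use (2.1) at $w=0$, with $F=\phi(z)$, $W=0$, and $U$ equal to $q/\varepsilon$ on these two hyperplanes and zero elsewhere. Let $q\to\infty$. By (C1) and (2.2), there is a measure $\rho$ of mass at most $\frac12$ on the two hyperplanes such that
$$S(z)\le\int S(z-z')\,\rho(dz')$$
whenever the $x_1$-coordinate of $z$ exceeds $\tau$ in modulus. Hence $\alpha(R)=\sup_t\int_{|x_1|>R}S(t,x)\,dx$ satisfies $\alpha(R+t_1)\le\alpha(R)/2$. Since $\alpha\le\bar\sigma$, (a) follows.

(b) Use (2.1) at $w=(t,x)$, with $F=\phi(-t',x')$, $W=s\delta_0$ and $U=q(\delta_0+\delta_{L/2})$. Integrate in $x'$ and let $q\to\infty$. By (2.2), (C1) and the bound $qv_q\le C$, the integral is at most $Cv_s(t')+C\sigma(L/2-t')$. Now use (3.2) and Lemma 2.2. ∎

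For $y\in\mathfrak h_j$, abbreviate $\mu^{s\delta_0,\,y\delta_0}$ to $\mu_j^{s,y}$.

**Proposition 3.4.** *Fix $F\in\mathcal C$ and $s\ge0$. As $j$ and $y$ vary, the functions $g(x)=\operatorname{Cov}_j^{s,y}(F,\phi(0,x))$ form a relatively compact subset of $\mathfrak h$.*

*Proof.* Write $F=(F+\langle k_F,\phi\rangle)-\langle k_F,\phi\rangle$. It suffices to treat increasing functions with $0\le\partial F\le k:=2k_F$. Then $0\le g\le Sk$ on $\Pi$. By (3.6) and Corollary 3.3(a), these functions are bounded in $L^1\cap L^\infty$ and have uniformly small tails.

Let $r>s\vee r_0$, $u=S_r(g\delta_0)$ and $\tilde g=r\,u|_\Pi$. By (2.1) with $U=(r-s)\delta_0$, we have $g\le S_rk+\tilde g$. Also $\int\tilde g=rv_r(0)\int g$. Therefore (3.2) and (3.6) give
$$\|g-\tilde g\|_1=2\int(g-\tilde g)_++\int(\tilde g-g)\le C_F\frac{\log r}r .$$
Both $g$ and $\tilde g$ are bounded by $C_F$, so $\|g-\tilde g\|_2^2\le C_F\log r/r$.

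By (3.1), $\|u\|_{H^1}\le C_F$. Apply the trace inequality $\|f\|^2_{L^2(\Pi)}\le C\|f\|_2\|f\|_{H^1}$ to $f=u(\cdot+z)-u$, for a spatial lattice vector $z$. This yields
$$\|g(\cdot+z)-g\|_2^2\le C_F\big(\log r/r+r^2|z|\big).$$
For arbitrary $z$ the same bound holds with $|z|+2\varepsilon$ in place of $|z|$, because $g$ is piecewise constant. The tail bound makes the boundary of the fundamental box negligible as $j\to\infty$. Each single $j$ contributes a bounded subset of $\mathfrak h_j$. The Kolmogorov–Riesz theorem concludes the proof. ∎

## 4. The Markov property

Let $B$ be a cylindrical Brownian motion on $\mathfrak h$, independent of $\phi$, and set
$$Y_s=s\phi_0+B_s\in X .$$
We use this observation under both $\mu_j$ and $\mu$, and we include $B$ in $\mathbb E_j$ and $\mathbb E$. For bounded $F$, let $u^j_{s,F}(Y_s)=\mathbb E_j[F|Y_s]$ and $u_{s,F}(Y_s)=\mathbb E[F|Y_s]$.

The bridge $(Y_q-\frac qsY_s)_{q\le s}$ is independent of $(\phi,Y_s)$. So conditioning a function of $\phi$ on $Y_s$ is the same as conditioning it on $(Y_q)_{q\le s}$. Since $Y_s/s\to\phi_0$, martingale convergence gives
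$$u_{s,F}(Y_s)\to\mathbb E[F|\Sigma_0]\quad\text{in }L^2,\text{ as }s\to\infty.\tag{4.1}$$
On the lattice, the law of $\phi$ given $Y_s=y$ is $\mu_j^{s,\pi_jy}$. Hence $u^j_{s,F}$ is smooth, and
$$Du^j_{s,F}(y)=\operatorname{Cov}_j^{s,\pi_jy}(F,\phi_0).\tag{4.2}$$

**Definition 4.1.** Fix $s$. Uniformly bounded Borel functions $U_j$ on $X$ *converge strongly* to $U$ if, for each $\eta>0$, some $V\in\mathcal C_0$ satisfies
$$\mathbb E|U-V|^2(Y_s)<\eta,\qquad\limsup_j\mathbb E_j|U_j-V|^2(Y_s)<\eta .$$

Expectations of Lipschitz functions of finitely many strongly convergent sequences converge. This follows by replacing each sequence with its approximant $V$.

**Proposition 4.2.** *For all $s\ge0$ and $F\in\mathcal C$, $u^j_{s,F}\to u_{s,F}$ strongly.*

*Proof.* For $V\in\mathcal C_0$ we have $\mathbb E_j[FV(Y_s)]\to\mathbb E[FV(Y_s)]$. Expanding the square in Definition 4.1, we see that it suffices to prove
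$$\limsup_j\mathbb E_j\,\mathbb E_j[F|Y_s]^2\le\mathbb E\,\mathbb E[F|Y_s]^2 .\tag{4.3}$$
This is clear for $s=0$. Assume it at level $s$ for all $F\in\mathcal C$. We prove it at level $s+\tau$, for $0<\tau\le1/(2\bar\sigma)$. Put $Y'=Y_{s+\tau}-Y_s$.

*Step 1.* Fix $\eta>0$. By Proposition 3.4 and (4.2), some $P=P_n$ satisfies $\|(1-P)Du^j_{s+\tau,F}\|\le\eta$ everywhere, for all $j$.

Given $Y_s$, the component of $Y'$ in the finite-dimensional space $\mathfrak h_j+P\mathfrak h$ has density proportional to
$$e^{-\|y\|^2/2\tau}\int e^{\langle y,\phi_0\rangle-\tau\|\phi_0\|^2/2}\,d\mu_j^{s,\pi_jY_s}.$$
The Hessian of its negative logarithm is $1/\tau$ minus a covariance operator of $\phi_0$. By (C1) and (C2), that operator has norm at most $\bar\sigma$. So the Hessian is at least $1/(2\tau)$.

This bound persists after conditioning on $PY'$. The Brascamp–Lieb inequality [BL] then gives
$$\operatorname{Var}_j\big(u^j_{s+\tau,F}(Y_{s+\tau})\,\big|\,Y_s,PY'\big)\le2\tau\eta^2 .$$
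Consequently,
$$\mathbb E_j\,\mathbb E_j[F|Y_{s+\tau}]^2\le\mathbb E_j\,\mathbb E_j[F|Y_s,PY']^2+2\tau\eta^2 .$$

*Step 2.* Let $\Gamma_z\in\mathcal C$ be the Gaussian density of $PY'$ at $z$, given $\phi$. Bayes' formula gives
$$\mathbb E_j\,\mathbb E_j[F|Y_s,PY']^2=\int_{P\mathfrak h}\mathbb E_j\frac{\mathbb E_j[F\Gamma_z|Y_s]^2}{\mathbb E_j[\Gamma_z|Y_s]}\,dz ,$$
and the same identity holds for $\mathbb E$.

The function $\alpha^2/\beta$ is Lipschitz on the cone $\{|\alpha|\le\|F\|_\infty\beta\}$. By the induction hypothesis, the integrand therefore converges for each $z$. It is bounded by $\|F\|_\infty^2\,\mathbb E_j\Gamma_z$, and the probability densities $z\mapsto\mathbb E_j\Gamma_z$ converge in $L^1(dz)$ by Scheffé's lemma. So the integrals converge to
$$\mathbb E\,\mathbb E[F|Y_s,PY']^2\le\mathbb E\,\mathbb E[F|Y_{s+\tau}]^2 .$$
Letting $\eta\to0$ proves (4.3) at level $s+\tau$. ∎

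*Proof of Theorem 1.1.* Let $F_+,F_-\in\mathcal C$ involve only positive, respectively negative, times. By Lemma 2.1(a) and Corollary 3.3(b), for $s\ge r_0$,
$$|\operatorname{Cov}_j(F_+,F_-|Y_s)|\le C_{F_\pm}(1/s+1/L_j).$$
Apply Proposition 4.2 to $F_+$, $F_-$ and $F_+F_-$. This gives $|\operatorname{Cov}(F_+,F_-|Y_s)|\le C_{F_\pm}/s$ a.s. By (4.1), $\operatorname{Cov}(F_+,F_-|\Sigma_0)=0$. Conditional independence follows by density.

The time reflection $\Theta$ preserves $\mu$ and fixes $\phi_0$. So for $F,F'\in L^2(\Sigma_+)$, the Osterwalder–Schrader product is
$$\mathbb E[\Theta F\cdot F']=\mathbb E\big[\mathbb E[F|\Sigma_0]\,\mathbb E[F'|\Sigma_0]\big].$$
The resulting isometry is onto $L^2(\nu)$, because $\Sigma_0\subset\Sigma_+$ by $L^2$-continuity. By stationarity the Markov property holds at every time. Hence time translation corresponds to $T_t$. ∎

## 5. The Rademacher property and the Hamiltonian

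Let
$$Q(f)=\lim_{t\downarrow0}\frac1{2t}\,\mathbb E\big(f(\phi_t)-f(\phi_0)\big)^2$$
be the closed form of $H$. The limit is monotone by the spectral theorem.

### 5.1. The form on cylinder functions

**Proposition 5.1.** *We have $\mathcal C_0\subset\operatorname{Dom}Q$, and $Q=\mathcal E$ on $\mathcal C_0$.*

*Proof.* Write $\Delta_th=\phi_t(h)-\phi_0(h)$. By (C5) these increments are uniformly sub-Gaussian, so their lattice moments converge. Moreover $q(h):=\lim_{t\downarrow0}t^{-1}\mathbb E(\Delta_th)^2\le\|h\|^2$.

*Step 1: $q(h)=\|h\|^2$.* The quadratic form $\|h\|^2-q(h)$ is non-negative. So it suffices to show that it vanishes for $0\le h\in C_c^\infty$.

Let $d=3$. We have
$$\tfrac12\mathbb E_j(\Delta_th)^2=\int\big(S(0,x)-S(t,x)\big)\gamma_j(x)\,dx ,$$
where $\gamma_j\ge0$ is the autocorrelation of $\pi_jh$. The integrand is non-negative by (C4), so we may restrict the integral to $|x|\le Rt$. Use $|S-G|\le C$ and the convergence of $G$ to $e^{-|w|}/(4\pi|w|)$. Letting $j\to\infty$ and then $t\to0$ gives
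$$q(h)\ge\frac{\|h\|^2}{2\pi}\int_{|\xi|\le R}\Big(\frac1{|\xi|}-\frac1{\sqrt{1+|\xi|^2}}\Big)d\xi=\big(R+1-\sqrt{1+R^2}\big)\|h\|^2 .$$
Now let $R\to\infty$.

Let $d=2$. By (3.3) with $r=0$, the bound $u_4\le0$, and Lemma 2.2, we have $(C-\Delta)S\ge\varepsilon^{-2}1_{w=0}$. Hence the even function $c(t)=\mathbb E_j[\phi_t(h)\phi_0(h)]$ satisfies $-c''\ge\|\pi_jh\|^2\delta_0-C_h$ in the lattice sense. Summing twice gives $c(0)-c(t)\ge\frac t2\|\pi_jh\|^2-C_ht^2$. Again $q(h)\ge\|h\|^2$.

*Step 2: the quadratic variation is deterministic.* Let $\|h\|=1$. Divide $[0,\tau]$ into $n$ equal intervals, with left endpoints $t_i$ and increments $\xi_i$ of $\phi_t(h)$. Put $N_n=\tau^{-1}\sum_i\xi_i^2$. By (C5),
$$\mathbb E\,e^{\sum\theta_i\xi_i}\le e^{\tau\sum\theta_i^2/2n}.$$
Integrate this against independent centred Gaussians $\theta_i$ of variance $\beta n/\tau$, where $0<\beta<1$. We obtain $\mathbb E\,e^{\beta nN_n/2}\le(1-\beta)^{-n/2}$, and hence
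$$\mathbb E\Big(N_n-\tfrac1\beta\log\tfrac1{1-\beta}\Big)_+\le\frac2{\beta n}.$$
Let $n\to\infty$ and then $\beta\to0$. Since $\mathbb EN_n\to1$ by Step 1, we get $N_n\to1$ in $L^1$.

*Step 3.* For $V\in\mathcal C_0$, stationarity and $\|\xi_i^2\|_2\le C\tau/n$ give
$$\frac n\tau\,\mathbb E\big[V(\phi_0)(\Delta_{\tau/n}h)^2\big]=\frac1\tau\,\mathbb E\sum_iV(\phi_{t_i})\xi_i^2=\mathbb E[V(\phi_0)N_n]+O_V(\sqrt\tau).$$
Take $\tau$ and $n$ to be powers of $2$. It follows that $t^{-1}\mathbb E[V(\phi_0)(\Delta_th)^2]\to\|h\|^2\int V\,d\nu$ along $t=2^{-l}$. Polarization in $h$ and Taylor's formula now give $Q(F)=\mathcal E(F)$ for $F\in\mathcal C_0$. ∎

Thus $\mathcal E$ is closable and $Q$ extends $(\mathcal E,\mathcal F)$. The gradient extends to a closed operator $D:\mathcal F\to L^2(\nu;\mathfrak h)$.

### 5.2. The Rademacher property

The next argument is the usual inf-convolution argument for extended metric-topological spaces; compare [AES].

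**Proposition 5.2.** *If $f\in L^\infty(\nu)$ is $\ell$-Lipschitz, then $f\in\mathcal F$ and $\|Df\|\le\ell$ a.e.*

*Proof.* Consider
$$\mathcal L=\{g\in\mathcal F:\ |g|\le\|f\|_\infty,\ \|Dg\|\le\ell\}.$$
This set is convex, closed and bounded in $\mathcal F$. By weak compactness, it is closed under convergence in measure.

By Lusin's theorem there are compact sets $K$, of measure arbitrarily close to $1$, on which $f$ is continuous, $\ell$-Lipschitz and bounded by $\|f\|_\infty$. Set
$$f_n(\phi)=\|f\|_\infty\wedge\min_{\psi\in K}\big(f(\psi)+\ell\|P_n(\phi-\psi)\|\big).$$
This is a bounded $\ell$-Lipschitz function of $P_n\phi$, so $f_n\in\mathcal L$ by mollification. The sequence increases, and by compactness its limit equals $f$ on $K$. Hence $f$ is a limit in measure of elements of $\mathcal L$. ∎

### 5.3. Lipschitz versions

We have no control over translates of $\nu$, but the law of $Y_s$ is quasi-invariant. By the Cameron–Martin formula, under both $\mathbb E_j$ and $\mathbb E$,
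$$\mathbb E|\Psi(Y_s+h)|\le e^{\|h\|^2/2s}\big(\mathbb E\,\Psi(Y_s)^2\big)^{1/2},\qquad h\in\mathfrak h.\tag{5.1}$$

**Lemma 5.3.** *Let $U_j\to U$ and $0\le V_j\to V$ strongly, and let $h\in\mathfrak h$. Suppose that, for all $j$ and $y$,*
$$|U_j(y+h)-U_j(y)|\le\int_0^1V_j(y+\theta h)^{1/2}\,d\theta .$$
*Then $U$ and $V$ satisfy the same inequality at $y=Y_s$, almost surely.*

*Proof.* Consider the expectation, at $y=Y_s$, of the positive part of the left side minus the right side. By (5.1) and $|\sqrt\alpha-\sqrt\beta|\le|\alpha-\beta|^{1/2}$, it is continuous in $U\in L^2$ and $V\in L^1$, uniformly in $j$. For fixed $U,V\in\mathcal C_0$ with $V\ge0$, it converges as $j\to\infty$. Approximating as in Definition 4.1, we see that it vanishes for the limit. ∎

**Lemma 5.4.** *Let $f\in L^\infty(\nu)$ and $u_s=u_{s,f(\phi_0)}$. Suppose that $\ell_s\to\ell$ and that, for all large $s$ and all $h\in\mathfrak h$,*
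$$|u_s(Y_s+h)-u_s(Y_s)|\le\ell_s\|h\|/s\quad\text{a.s.}$$
*Then $f$ is $\ell$-Lipschitz.*

*Proof.* Choose $u_s$ bounded and Borel, and define $g_s(\phi)=\mathbb E\,u_s(s\phi+B_s)$ for every $\phi\in X$. By Fubini's theorem, for $\nu$-a.e. $\phi$,
$$|g_s(\phi+h)-g_s(\phi)|\le\ell_s\|h\|$$
for all $h$ in a countable dense subset of $\mathfrak h$. By the Cameron–Martin formula, $h\mapsto g_s(\phi+h)$ is continuous. So the bound holds for all $h\in\mathfrak h$.

By Jensen's inequality and (4.1), $g_s\to f$ in $L^2(\nu)$. Pass to an a.e. convergent subsequence. ∎

*Proof of Theorem 1.2.* Let $g\in\mathcal C_0$, $t>0$ and $F=g(\phi_t)\in\mathcal C$. By (4.2), Lemma 2.1(a) and (3.6), we have $\|Du^j_{s,F}\|\le C_F/s$ for $s\ge r_0$.

By Proposition 4.2 and Lemma 5.3, the function $u_{s,F}=u_{s,(T_tg)(\phi_0)}$ satisfies the hypothesis of Lemma 5.4 with $\ell_s=C_F$. Thus $T_tg$ is Lipschitz. By Proposition 5.2, $T_tg\in\mathcal F$.

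The operator $T_t$ is bounded from $L^2(\nu)$ to $\operatorname{Dom}Q$, and $T_tf\to f$ in $\operatorname{Dom}Q$ as $t\to0$. Since $\mathcal C_0$ is dense in $L^2(\nu)$, the functions $T_tg$ are dense in $\operatorname{Dom}Q$. By Proposition 5.1, $\mathcal F$ is a closed subspace of $\operatorname{Dom}Q$. Hence $\mathcal F=\operatorname{Dom}Q$.

Finally, by Theorem 1.1, $\mu$ is the law of the stationary Markov process with marginal $\nu$ and semigroup $T_t$. ∎

## 6. The Sobolev-to-Lipschitz property and Varadhan asymptotics

Put $\kappa_s=\exp(C\log s/s)$, with $C$ large. By (3.2), for $r\ge s\ge r_0$,
$$s\,v_s(0)\le\kappa_s,\qquad\exp\int_s^rv_q(0)\,dq\le\kappa_s\,\frac rs .$$

**Proposition 6.1.** *If $f\in\mathcal F\cap L^\infty(\nu)$ and $\|Df\|\le1$ a.e., then $f$ is $1$-Lipschitz.*

*Proof. Step 1.* Let $F\in\mathcal C_0$, regarded as a function of $\phi_0$. We follow the variance computation of [Eld, CE]. Work on the lattice, conditionally on $Y_s=y$, and let $\mathcal V(r)=\mathbb E_j[\operatorname{Var}_j(F|Y_r)\,|\,Y_s=y]$.

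By (C2), the conditional covariance operator of $\phi_0$ given $Y_r$ has norm at most $v_r(0)$. So (4.2) and the Cauchy–Schwarz inequality give
$$\|Du^j_{r,F}(Y_r)\|^2\le v_r(0)\operatorname{Var}_j(F|Y_r).\tag{6.1}$$
The martingale $u^j_{r,F}(Y_r)$ has bracket $\int\|Du^j_{r,F}(Y_r)\|^2dr$. Hence $\mathcal V'(r)\ge-v_r(0)\mathcal V(r)$, and so $\mathcal V(s)\le\kappa_s\,r\mathcal V(r)/s$.

Using $F\big((Y_r-Y_s)/(r-s)\big)$ as an estimator of $F(\phi_0)$, Taylor's formula gives
$$\limsup_{r\to\infty}r\mathcal V(r)\le u^j_{s,\|DF\|^2}(y).$$
Together with (6.1), this yields
$$\|Du^j_{s,F}\|^2\le(\kappa_s/s)^2\,u^j_{s,\|DF\|^2}\quad\text{everywhere.}$$

*Step 2.* Integrate the last bound along segments, and apply Proposition 4.2 and Lemma 5.3. For each $h\in\mathfrak h$, almost surely,
$$|u_{s,F}(Y_s+h)-u_{s,F}(Y_s)|\le\frac{\kappa_s}s\|h\|\int_0^1u_{s,\|DF\|^2}(Y_s+\theta h)^{1/2}\,d\theta .$$
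Choose $F_n\in\mathcal C_0$ with $F_n\to f$ in $\mathcal F$. Then $\|DF_n\|^2\to\|Df\|^2$ in $L^1(\nu)$. By (5.1), as in Lemma 5.3, the inequality passes to $f$. Its right side is then at most $\kappa_s\|h\|/s$. Since $\kappa_s\to1$, Lemma 5.4 applies with $\ell=1$. ∎

*Proof of Theorem 1.3.* The first assertion is the conjunction of Propositions 5.2 and 6.1. The second follows the scheme of [DS, §4].

The form $(\mathcal E,\mathcal F)$ is a local Dirichlet form on a probability space, with $1\in\mathcal F$, $\mathcal E(1)=0$ and carré du champ $\|Df\|^2$. By Theorem 1.2, its semigroup is $e^{-tH}$. The theorem of Hino and Ramírez [HR] states that, for such a form, the limit in Theorem 1.3 exists and equals $\bar{\mathsf d}(A,B)^2$, where
$$\bar{\mathsf d}(A,B)=\sup\Big\{\operatorname*{ess\,inf}_Bf-\operatorname*{ess\,sup}_Af:\ f\in\mathcal F\cap L^\infty(\nu),\ \|Df\|\le1\Big\}.$$

By Proposition 6.1, each such $f$ is $1$-Lipschitz on a set of full measure. Hence the difference above is at most $\mathsf d(A',B')$ for suitable $A',B'$. This proves $\bar{\mathsf d}(A,B)\le\sup\mathsf d(A',B')$.

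Conversely, fix $A',B'$. Shrinking $A'$ by a null set, we may assume that it is $\sigma$-compact. For compact $K$, the function $\mathsf d(\cdot,K)=\sup_n\min_{\psi\in K}\|P_n(\cdot-\psi)\|$ is Borel. So $f=\mathsf d(\cdot,A')\wedge R$ is Borel and $1$-Lipschitz. By Proposition 5.2 it is admissible, and $\bar{\mathsf d}(A,B)\ge\mathsf d(A',B')\wedge R$. Let $R\to\infty$. ∎
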